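\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,total={6.5in,10in}]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Carleson's $\eps^2$ Condition Implies Parabolic Rectifiability]{Carleson's $\eps^2$ Condition Implies Parabolic Rectifiability}
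\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a parabolic version of Carleson's $\eps^2$ conjecture. Given two disjoint Borel sets in $\R^n\times\R$, $n\geq2$, the points at which Carleson's square function is finite are covered, up to a null set, by countably many regular Lip$(1,1/2)$ graphs. The approximating half-space may depend on both the radius and the time, and only the past of each point is used. For open sets with a two-sided density condition, we characterize these points up to a null set. If the boundary is also Ahlfors--David regular, the corresponding Carleson measure estimate is equivalent to parabolic uniform rectifiability.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a Jordan curve in the plane. Carleson's coefficient $\eps(x,r)$ measures how far the longest arcs of $\partial B(x,r)$ on the two sides of $\Gamma$ are from being half-circles. It arose in the study of harmonic measure \cite{BCGJ}. Carleson conjectured that, up to zero length, $\int_0^1\eps(x,r)^2\,dr/r$ is finite exactly at the tangent points of $\Gamma$; see \cite{BJ}. Jaye, Tolsa, and Volberg's methods for singular integrals do not apply directly to such a coefficient, and the conjecture remained open until the work of Jaye, Tolsa, and Villa \cite{JTV}. Fleschler, Tolsa, and Villa \cite{FTV} then introduced a coefficient for two arbitrary disjoint Borel subsets of $\R^n$. They proved that the set where its square function is finite is $(n-1)$-rectifiable. Casey, Tolsa, and Villa \cite{CTV} obtained a quantitative version for Ahlfors regular domains. See also \cite{CET}.

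In the geometry of the heat equation, rectifiability takes a different form. Caloric measure can be singular on a Lip$(1,1/2)$ graph \cite{KW,LS}, and the appropriate building blocks are the \emph{regular} Lip$(1,1/2)$ graphs of Lewis and Murray \cite{LM}. Hofmann, Lewis, and Nystr\"om \cite{HLN1,HLN2} introduced parabolic uniform rectifiability. The qualitative theory is more recent. Bortz, Egert, Ferris, and Saari \cite{BEFS} relate a Dini condition on $\beta$-numbers to caloric measure. Characterizations of parabolic rectifiable measures by Jones' square function have been announced by Koirala \cite{K} and by Bortz, Gurung, Hidalgo-Palencia, and Hyde \cite{BGHH}. As far as we know, no parabolic version of Carleson's conjecture has been proved. We prove one here.

Fix $n\geq2$. We equip $\PP^n=\R^n\times\R$ with the metric
\[
d(P,Q)=\max\{|X-Y|,|t-s|^{1/2}\},\qquad P=(X,t),\quad Q=(Y,s).
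\]
Throughout, $P$ and $Q$ have these coordinates. We write $C_r(P)$ for the closed ball of this metric and $\HH$ for its $(n+1)$-dimensional Hausdorff measure. Balls in $\PP^{n-1}$ are denoted by $C'_r$. For $\psi:\PP^{n-1}\to\R$, set
\[
\gamma_\psi(p,r)^2:=\inf_A\avg_{(y,s)\in C'_r(p)}\frac{|\psi(y,s)-A(y)|^2}{r^2},
\]
where $A$ ranges over affine functions of the spatial variable. We call $\psi$ \emph{regular Lip$(1,1/2)$} if it is Lipschitz for $d$ and
\begin{equation}\label{regular}
\int_0^R\int_{C'_R(p)}\gamma_\psi(w,r)^2\,dw\,\frac{dr}r\leq CR^{n+1}
\qquad\text{for all }p\text{ and }R.
\end{equation}
For Lipschitz $\psi$, this is equivalent to $D_t^{1/2}\psi$ belonging to parabolic BMO \cite{H,HLN2}. A \emph{regular graph} is the image of a set $\{(x,\psi(x,t),t)\}$, with $\psi$ regular, under a spatial rotation.

Let $\Omega^+,\Omega^-\subset\PP^n$ be disjoint Borel sets. Put $\|(X,t)\|=(|X|^4+t^2)^{1/4}$. Let $\varsigma_{P,r}$ be the probability measure on the parabolic sphere $\{Q:\|Q-P\|=r\}$ given by polar coordinates, so that $dQ=c_nr^{n+1}\,d\varsigma_{P,r}\,dr$. The parabolic Carleson coefficient is
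\[
\eps(P,r):=\min_{|\nu|=1}\varsigma_{P,r}\big((H^+_\nu\setminus\Omega^+)\cup(H^-_\nu\setminus\Omega^-)\big),
\qquad H_\nu^\pm=\{Q:\pm\nu\cdot(Y-X)>0\}.
\]
We will also use a weaker quantity. Let $\Omega^\pm_\tau\subset\R^n$ be the slices at time $\tau$, let $f_\tau=1_{\Omega^+_\tau}-1_{\Omega^-_\tau}$, and set
\begin{align*}
E(X,\rho,\tau)&:=\min_{|\nu|=1}\avg_{W\in\partial B(X,\rho)}|f_\tau(W)-\sgn(\nu\cdot(W-X))|,\\
a(P,r)&:=\avg_{(W,\tau)\in B(X,r)\times(t-r^2,t)}E(X,|W-X|,\tau).
\end{align*}
Up to constants, $E$ is the coefficient of \cite{FTV} for the slice at time $\tau$. Thus $a$ allows a different half-space for every radius and every time, and it sees only the past of $P$. Since $\varsigma_{P,u}$ is invariant under spatial rotations about $X$, we have $a(P,r)\lesssim r^{-n-2}\int_0^{2r}\eps(P,u)u^{n+1}\,du$. By Cauchy--Schwarz and Fubini,
\begin{equation}\label{hardy}
\int_0^Ra(P,r)^2\,\frac{dr}r\lesssim\int_0^{2R}\eps(P,r)^2\,\frac{dr}r.
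\end{equation}

Our main result is the following.

\begin{theorem}\label{main}
Let $\Omega^+,\Omega^-\subset\PP^n$ be disjoint Borel sets. Up to a set of $\HH$-measure zero, the set
\[
\mathcal G:=\Big\{P\in\PP^n:\int_0^1a(P,r)^2\,\frac{dr}r<\infty\Big\}
\]
is covered by countably many regular graphs. In particular, the same is true of the set where $\int_0^1\eps(P,r)^2\,dr/r<\infty$.
\end{theorem}

We assume no openness, connectivity, or finiteness of measure. Applying the theorem to time-independent sets and taking a typical slice recovers the rectifiability theorem of \cite{FTV}.

Suppose now that $\Omega^\pm$ are open, and put $\Sigma=\PP^n\setminus(\Omega^+\cup\Omega^-)$. We call $P$ a \emph{tangent point} if there is a unit vector $\nu$ with the following property: for each $\theta\in(0,1)$ there is $r>0$ such that
\begin{equation}\label{cones}
\{Q\in C_r(P):\pm\nu\cdot(Y-X)>\theta\,d(P,Q)\}\subset\Omega^\pm.
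\end{equation}
We will use the following two-sided density condition: there are $c,r_0>0$ such that
\begin{equation}\label{density}
\int_{t-r^2}^{t+r^2}\min_\pm|B(X,r)\cap\Omega_\tau^\pm|\,d\tau\geq cr^{n+2},
\qquad P\in\Sigma,\quad 0<r<r_0.
\end{equation}
It holds if each cylinder $C_r(P)$ with $P\in\Sigma$ contains corkscrew cylinders of $\Omega^+$ and $\Omega^-$ over a common time interval.

\begin{theorem}\label{char}
Let $\Omega^\pm$ be disjoint open sets satisfying \eqref{density}, and let $F\subset\PP^n$ be a Borel set. The following are equivalent.
\begin{enumerate}
\item $\int_0^1\eps(P,r)^2\,dr/r<\infty$ for $\HH$-a.e.\ $P\in F$.
\item $\int_0^1a(P,r)^2\,dr/r<\infty$ for $\HH$-a.e.\ $P\in F$.
\item $\HH$-a.e.\ point of $F$ is a tangent point, and $F$ is covered by countably many regular graphs up to a set of $\HH$-measure zero.
\end{enumerate}
\end{theorem}

Unlike in the Euclidean case, tangents alone do not imply (1). Subsection~\ref{examples} gives an example. There we also show that the exponent $2$ in Theorem~\ref{main} cannot be increased, and that \eqref{density} cannot be dropped from Theorem~\ref{char}.

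For the quantitative statement, let $\sigma=\HH|_\Sigma$. We say that $\Sigma$ is \emph{Ahlfors--David regular} (ADR) if $\sigma(C_r(P))\approx r^{n+1}$ for all $P\in\Sigma$ and $r>0$. Set
\[
\beta_\Sigma(P,r)^2:=\inf_L r^{-n-3}\int_{C_r(P)}\dist(Q,L)^2\,d\sigma(Q),
\]
where $L$ is the product of a hyperplane of $\R^n$ with the time axis. A function $h(P,r)$ satisfies the \emph{Carleson estimate} if
\[
\int_0^R\int_{C_R(P_0)}h(P,r)^2\,d\sigma(P)\,\frac{dr}r\leq CR^{n+1},\qquad P_0\in\Sigma,\quad R>0.
\]
An ADR set $\Sigma$ is \emph{parabolic uniformly rectifiable} if $\beta_\Sigma$ satisfies this estimate.

\begin{theorem}\label{pur}
Let $\Omega^\pm$ be disjoint open sets satisfying \eqref{density} with $r_0=\infty$, and suppose that $\Sigma$ is ADR. Then $\Sigma$ is parabolic uniformly rectifiable if and only if $\eps$ satisfies the Carleson estimate, and this holds if and only if $a$ satisfies it.
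\end{theorem}

The proofs in \cite{JTV,FTV} build a Lipschitz graph by a stopping-time argument and estimate the square function on it with the Fourier transform. We instead prove a pointwise inequality for pairs of points, Proposition~\ref{twopoint}. If the coefficient is small at $X$ and at $Y$, then $f_\tau$ is almost odd about both points, and hence almost periodic with period $2(Y-X)$. Passing from symmetry to periodicity is familiar from the study of symmetric measures \cite{M,JNT}. Our observation is that a band-limited test function turns this periodicity into a \emph{linear} bound for one component of $Y-X$, with no remainder.

In Section~\ref{graphs} we show that this inequality implies parabolic rectifiability. We apply the Euclidean theorems of Naber--Valtorta \cite{NV} and Azzam--Tolsa \cite{AT} to thickened and exact time slices, and then integrate in time. The results announced in \cite{K,BGHH} are not used. Section~\ref{tangents} contains the proofs of Theorems~\ref{char} and~\ref{pur}.

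\section{Small Coefficients Imply a Two-Point Estimate}

\subsection{Notation, Setting}

Euclidean balls $B(X,r)$ are closed. Let $\omega(W)=(1+|W|)^{-n-3}$. A function $g$ on $\R^n$ is \emph{hemispherical about $X$} if
\[
g(W)=\sgn\big(\nu(|W-X|)\cdot(W-X)\big)
\]
for some Borel map $\nu:(0,\infty)\to S^{n-1}$. Such a function is odd about $X$. For a Borel function $f:\R^n\to[-1,1]$, set
\[
m_f(X):=\inf_g\int|f(W)-g(W)|\,\omega(W-X)\,dW,
\]
where $g$ is hemispherical about $X$.

Let $m(X,\tau,r)$ be $m_f(0)$ for $f(W)=f_\tau(X+rW)$. Choosing a minimizing direction on each sphere in a Borel way, we see that
\[
m(X,\tau,r)=r^{-n}\int E(X,|W-X|,\tau)\,\omega\Big(\frac{W-X}r\Big)\,dW.
\]
Since $\omega\lesssim\sum_{j\geq1}2^{-j(n+3)}1_{B(0,2^j)}$, it follows that
\begin{equation}\label{bdef}
\avg_{\tau\in(t-3r^2,t)}m(X,\tau,r)\lesssim b(P,r):=\sum_{j\geq1}2^{-j}a(P,2^jr).
\end{equation}
The functions $a$ and $b$ are Borel and at most $2$. Also $a(P,r)\lesssim a(P,r')$ when $r\leq r'\leq2r$, and the same holds for $b$. By Young's inequality,
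\begin{equation}\label{bsum}
\sum_{k\geq0}b(P,2^{-k})^2<\infty\qquad\text{for every }P\in\mathcal G.
\end{equation}

Fix a nonzero radial Schwartz function $\chi\geq0$ on $\R^n$ whose Fourier transform $\widehat\chi(\xi)=\int\chi(W)e^{-i\xi\cdot W}dW$ is supported in $B(0,1)$. Define
\[
N(f):=\int f\,\nabla\chi\in\R^n.
\]
Integration by parts gives $N(\sgn(\nu\cdot W))=-c_\chi\nu$ for every unit vector $\nu$, with a constant $c_\chi>0$. Since $|\nabla\chi|\lesssim\omega$,
\begin{equation}\label{Nhalf}
|N(f)+c_\chi\nu|\lesssim\int|f(W)-\sgn(\nu\cdot W)|\,\omega(W)\,dW.
\end{equation}

\subsection{Symmetry About Two Centers}

\begin{lemma}\label{flux}
If $|Y|\leq1$, then
\begin{align}
\int|f(W+2Y)-f(W)|\,\omega(W)\,dW&\lesssim m_f(0)+m_f(Y),\label{period}\\
|N(f)\cdot Y|&\lesssim m_f(0)+m_f(Y).\label{fluxest}
\end{align}
\end{lemma}

\begin{proof}
Let $g$ and $g'$ be hemispherical about $0$ and $Y$, respectively. Then $g(-W)=-g(W)$ and $g'(W+2Y)=-g'(-W)$. Hence
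\[
f(W+2Y)-f(W)=(f-g')(W+2Y)+(f-g')(-W)-(f-g)(-W)-(f-g)(W).
\]
The weight $\omega$ is even and is comparable to its translates by vectors of length at most $2$. This proves \eqref{period}.

Put $v=2Y$ and define $\chi_v$ by
\[
\widehat{\chi_v}(\xi)=\widehat\chi(\xi)\,\frac{i\xi\cdot v}{e^{i\xi\cdot v}-1}.
\]
On the support of $\widehat\chi$ we have $|\xi\cdot v|\leq2<2\pi$. The quotient is therefore smooth there, uniformly in $v$, and $|\chi_v|\lesssim\omega$. By construction, $\chi_v(W+v)-\chi_v(W)=v\cdot\nabla\chi(W)$. Consequently
\[
N(f)\cdot v=\int\big(f(W-v)-f(W)\big)\chi_v(W)\,dW,
\]
and \eqref{fluxest} follows from \eqref{period}.
\end{proof}

Estimate \eqref{fluxest} says nothing if $N(f)$ is small. With only one center this can happen, because $\nu(\rho)$ may oscillate. The next lemma shows that a second center prevents it.

\begin{lemma}\label{rigid}
For all $\eta,\theta\in(0,1)$ there are $\kappa\in\{2^{-1},2^{-2},\dots\}$ and $\delta_0>0$ with the following property. If $\theta\kappa\leq|Y|\leq\kappa$ and $m_f(0)+m_f(Y)\leq\delta_0$, then there is a unit vector $\nu$ such that
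\[
\int|f(W)-\sgn(\nu\cdot W)|\,\omega(W)\,dW\leq\eta.
\]
\end{lemma}

\begin{proof}
Suppose that the statement fails for $\kappa=2^{-i}$ and $\delta_0=4^{-i}$, for every $i$. Let $f_i$ and $Y_i$ be counterexamples. After a rotation, $Y_i$ is a positive multiple of $e_1$. Choose $g_i$ hemispherical about $0$ with $f_i-g_i\to0$ in $L^1_{loc}$.

Any bounded sequence of integer multiples $Z_i$ of $2Y_i$ is reached in $O(2^i)$ steps of size $2Y_i$. By \eqref{period}, each step costs $O(4^{-i})$ in $L^1_{loc}$. Thus
\begin{equation}\label{transl}
g_i(\cdot+Z_i)-g_i\to0\quad\text{in }L^1_{loc}.
\end{equation}

We claim that $(g_i)$ is precompact in $L^1_{loc}$. Choose such multiples $Z=Z_i$ tending to $e_1$, and fix $R>0$. If $O$ is a rotation about the origin, then
\[
\|g_i\circ O-g_i\|_{L^1(B(0,R))}\lesssim_R\|O-I\|,
\]
because the analogous estimate holds on each sphere. We use this and \eqref{transl} alternately along the chain
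\[
g_i(W),\quad g_i(W+Z),\quad g_i(OW+OZ),\quad g_i(OW+OZ-Z),\quad g_i(W+Z-O^{-1}Z).
\]
We find that translation by $\pm(Z-O^{-1}Z)$ changes $g_i$ by at most $C_R\|O-I\|+o(1)$ in $L^1(B(0,R))$, where $o(1)$ is uniform in $O$.

Every small vector $h$ is a sum of at most three vectors of this form, with $\|O-I\|\lesssim|h|^{1/2}$. Indeed, one of them can match the component of $h$ orthogonal to $e_1$, leaving a multiple of $e_1$ of length $O(|h|)$. This remainder is obtained from the identity $(Z-OZ)+(Z-O^{-1}Z)=2(1-\cos\phi)Z$, where $O$ is a rotation by the angle $\phi$ in a plane containing $e_1$. Hence
\[
\|g_i(\cdot+h)-g_i\|_{L^1(B(0,R))}\leq C_R|h|^{1/2}+o(1),
\]
uniformly for small $h$. The claim follows from the Kolmogorov--Riesz theorem.

Pass to a subsequence with $g_i\to g$ in $L^1_{loc}$ and in $L^1(\partial B(0,\rho))$ for a.e.\ $\rho$. The functions $\sgn(\nu\cdot W)$ form a compact family on each sphere. So $g$ is hemispherical about $0$, with some direction function $\nu(\rho)$. By \eqref{transl}, $g$ is invariant under all translations in the direction $e_1$. Thus $g(W)=G(W')$ a.e., where $W'$ is the projection of $W$ onto $e_1^\perp$.

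In particular, $g$ is invariant under reflection in $e_1^\perp$, which forces $\nu(\rho)\perp e_1$ for a.e.\ $\rho$. For a.e.\ $\rho$ we then have $G(W')=\sgn(\nu(\rho)\cdot W')$ for a.e.\ $W'$ with $|W'|<\rho$. Hence $\nu(\rho)$ is a.e.\ equal to a constant $\nu$. Since the $f_i$ are bounded and $\omega$ is integrable, $\int|f_i-\sgn(\nu\cdot W)|\,\omega\to0$. This is a contradiction.
\end{proof}

\subsection{The Two-Point Estimate}

\begin{proposition}\label{twopoint}
For each $\theta\in(0,1)$ there are $\kappa\in\{2^{-1},2^{-2},\dots\}$, $\delta_1>0$, and $C_1\geq1$ with the following property. Let $P\in\PP^n$ and $r>0$. Suppose that some $Q_1=(Y_1,s_1)\in C_{\kappa r}(P)$ satisfies
\[
|Y_1-X|\geq\theta\kappa r,\qquad b(P,r)+b(Q_1,r)\leq\delta_1.
\]
Then there is a unit vector $\nu$ such that
\begin{equation}\label{tp}
|\nu\cdot(Y-X)|\leq C_1r\big(b(P,r)+b(Q,r)\big)\qquad\text{for every }Q\in C_r(P).
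\end{equation}
\end{proposition}

\begin{proof}
By \eqref{Nhalf}, we may choose $\eta$ so that the conclusion of Lemma~\ref{rigid} implies $|N(f)|\geq c_\chi/2$. Let $\kappa$ and $\delta_0$ be given by that lemma. Put $I=(t-2r^2,t-r^2)$ and $N_\tau=N(f_\tau(X+r\,\cdot))$. Define a seminorm on $\R^n$ by
\[
S(v):=\avg_{\tau\in I}|N_\tau\cdot v|.
\]
If $Q\in C_r(P)$, then $I\subset(s-3r^2,s)$. So \eqref{bdef} gives $\avg_Im(Y,\tau,r)\lesssim b(Q,r)$, and \eqref{fluxest} yields
\[
S(Y-X)\lesssim r\big(b(P,r)+b(Q,r)\big).
\]

If $\delta_1$ is small, Chebyshev's inequality shows that $m(X,\tau,r)+m(Y_1,\tau,r)\leq\delta_0$ on at least half of $I$. For these $\tau$ we have $|N_\tau|\geq c_\chi/2$. Hence $S(e_l)\geq c_\chi/(4n)$ for some coordinate vector $e_l$. By the Hahn--Banach theorem there is $u\in\R^n$ with $u\cdot e_l=S(e_l)$ and $|u\cdot v|\leq S(v)$ for all $v$. Take $\nu=u/|u|$.
\end{proof}

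\section{The Two-Point Estimate Implies Parabolic Rectifiability}\label{graphs}

\subsection{Flat Sets}

\begin{definition}\label{flatdef}
A bounded Borel set $F\subset\PP^n$ is \emph{$\delta$-flat} if there are Borel functions $\alpha_k:F\to[0,\infty)$, $k\in\Z$, with $\sum_k\alpha_k^2\leq\delta^2$, such that at least one of the following holds for each $P\in F$ and $k\in\Z$.
\begin{enumerate}
\item[(i)] $|Y-X|\leq2^{-k-2}$ for every $Q\in F\cap C_{2^{-k}}(P)$.
\item[(ii)] There is a unit vector $\nu_k(P)$ such that, for every $Q\in F\cap C_{2^{-k}}(P)$,
\[
|\nu_k(P)\cdot(Y-X)|\leq2^{-k}\big(\alpha_k(P)+\alpha_k(Q)\big).
\]
\end{enumerate}
\end{definition}

Borel subsets of $\delta$-flat sets are $\delta$-flat. From now on $\delta>0$ is a small constant depending only on $n$.

\begin{lemma}\label{cover}
The set $\mathcal G$ is contained in a countable union of $\delta$-flat sets. On each of them, $\alpha_k(P)=C_1\kappa^{-1}b(P,2^{-k}/\kappa)$ for all large $k$.
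\end{lemma}

\begin{proof}
Apply Proposition~\ref{twopoint} with $\theta=1/4$, and define $\alpha_k$ by the formula in the statement. By \eqref{bsum}, the sets $\mathcal G_j=\{P:\sum_{k\geq j}\alpha_k(P)^2\leq\delta^2\}$ cover $\mathcal G$.

Let $F$ be a Borel subset of $\mathcal G_j$ of diameter at most $2^{-j-2}$. For $k<j$, alternative (i) holds, and we redefine $\alpha_k=0$. If $k\geq j$ and (i) fails at $P\in F$, then the hypothesis of Proposition~\ref{twopoint} holds with $r=2^{-k}/\kappa$, provided $2\delta\leq\delta_1$. Its conclusion gives (ii).
\end{proof}

For a measure $\mu$ on $\R^n$, set
\[
\beta_\mu(Y,u)^2:=\inf_Vu^{-n-1}\int_{B(Y,u)}\dist(W,V)^2\,d\mu(W),
\]
where $V$ ranges over affine hyperplanes. We use two Euclidean results. The first is a special case of the discrete Reifenberg theorem.

\begin{theorem}[{\cite[Theorem~3.4]{NV}}]\label{NV}
There are $\delta_*,D_*>0$, depending only on $n$, with the following property. Let $0<r\leq R$, let $Z$ be a $2r$-separated subset of a ball of radius $R$, and let $\mu=r^{n-1}\sum_{Y\in Z}\delta_Y$. If
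\[
\int_{B(W,\rho)}\int_0^\rho\beta_\mu(Y,u)^2\,\frac{du}u\,d\mu(Y)\leq\delta_*^2\rho^{n-1}
\]
for every ball $B(W,\rho)$, then $\mu(\R^n)\leq D_*R^{n-1}$.
\end{theorem}

\begin{theorem}[\cite{AT}]\label{AT}
Let $S\subset\R^n$ be a Borel set with $\HH^{n-1}(S)<\infty$, and let $\mu=\HH^{n-1}|_S$. If $\int_0^1\beta_\mu(Y,u)^2\,du/u<\infty$ for $\mu$-a.e.\ $Y$, then $S$ is $(n-1)$-rectifiable.
\end{theorem}

\subsection{Packing Estimates on Time Slices}

We write $F_t=\{X:(X,t)\in F\}$.

\begin{lemma}\label{packing}
There is $D=D(n)$ with the following property. Let $F$ be $\delta$-flat, $t\in\R$, and $r>0$. Let $Z\subset\R^n$ be a $2r$-separated set such that each $Y\in Z$ is the spatial coordinate of a point $P_Y\in F$ whose time coordinate is within $r^2$ of $t$. Then
\[
\#\big(Z\cap B(X,R)\big)\leq D(R/r)^{n-1}\qquad\text{for all }X\in\R^n\text{ and }R\geq r.
\]
\end{lemma}

\begin{proof}
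We induct on the scale, as in \cite{NV}. Choose $D\geq D_*$ so that the estimate holds for $R\leq2r$ by separation alone. Let $R>2r$, and assume the estimate for all radii in $[r,R/2]$. Put $\mu=r^{n-1}\sum_{Y\in Z\cap B(X,R)}\delta_Y$. By the induction hypothesis and a covering argument,
\begin{equation}\label{growth}
\mu(B(W,\rho))\lesssim D\rho^{n-1}\qquad\text{for all }W\text{ and all }\rho\geq r.
\end{equation}

Fix $Y\in\operatorname{supp}\mu$, and write $\beta_k=\beta_\mu(Y,2^{-k})$ and $\alpha_k(Y)=\alpha_k(P_Y)$. If $2^{-k}<2r$, then $\beta_k=0$. If $2^{-k}\geq2r$, then $P_W\in C_{2^{-k}}(P_Y)$ for every $W\in Z\cap B(Y,2^{-k})$. When (i) holds at $P_Y$, all these points $W$ lie in $B(Y,2^{-k-1})$, so $\beta_k^2=2^{-n-1}\beta_{k+1}^2$. When (ii) holds,
\[
\beta_k^2\lesssim T_k(Y):=2^{k(n-1)}\int_{B(Y,2^{-k})}\big(\alpha_k(Y)^2+\alpha_k(W)^2\big)\,d\mu(W).
\]
In both cases,
\begin{equation}\label{betarec}
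\beta_k^2\leq CT_k(Y)+\tfrac12\beta_{k+1}^2.
\end{equation}
Summing in $k$ and absorbing the last term, we obtain
\[
\int_0^\rho\beta_\mu(Y,u)^2\,\frac{du}u\lesssim\sum_{2r\leq2^{-k}<2\rho}T_k(Y).
\]
By Fubini's theorem and \eqref{growth}, the integral of the right-hand side over $B(W,\rho)$ is at most
\[
CD\int_{B(W,3\rho)}\sum_k\alpha_k^2\,d\mu\leq CD^2\delta^2\rho^{n-1}.
\]
For small $\delta$, Theorem~\ref{NV} gives $\mu(\R^n)\leq D_*R^{n-1}$. This closes the induction.
\end{proof}

Covering arguments show that a set of $\HH$-measure zero has $\HH^{n-1}$-null slices for a.e.\ $t$. The packing estimate gives a converse for flat sets.

\begin{lemma}\label{slices}
Let $F$ be $\delta$-flat.
\begin{enumerate}
\item[(a)] $\HH(F)<\infty$.
\item[(b)] If $\HH^{n-1}(F_t)=0$ for a.e.\ $t$, then $\HH(F)=0$.
\item[(c)] For every $t$, the slice $F_t$ is $(n-1)$-rectifiable and has finite $\HH^{n-1}$-measure.
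\end{enumerate}
\end{lemma}

\begin{proof}
Let $\{(X_i,t_i)\}$ be a maximal $2r$-separated subset of $F$, and set $M_r(t)=\#\{i:|t_i-t|\leq r^2\}$. The spatial coordinates of the points counted by $M_r(t)$ are $2r$-separated, so Lemma~\ref{packing} applies to them. Since $\int M_r\,dt$ equals $2r^2$ times the number of points,
\begin{equation}\label{fubini}
\HH(F)\lesssim\liminf_{r\to0}\int r^{n-1}M_r(t)\,dt.
\end{equation}
For $r\leq1$, the integrands are uniformly bounded and vanish outside a fixed interval. This proves (a).

By (a) and inner regularity, it suffices to prove (b) for compact $F$. Suppose that $\HH^{n-1}(F_t)=0$. Cover $F_t$ by finitely many open balls, of radii $\rho_l$, with $\sum_l\rho_l^{n-1}$ as small as we wish. By compactness, for small $r$ these balls contain all the points $X_i$ counted by $M_r(t)$. Lemma~\ref{packing} then gives $r^{n-1}M_r(t)\leq D\sum_l\rho_l^{n-1}$. Hence $r^{n-1}M_r(t)\to0$. Now (b) follows from \eqref{fubini} and bounded convergence.

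To prove (c), apply Lemma~\ref{packing} to maximal $2r$-separated subsets of $F_t\cap B(X,R)$ and let $r\to0$. This shows that $\mu=\HH^{n-1}|_{F_t}$ is finite and satisfies $\mu(B(X,R))\lesssim R^{n-1}$. In particular, the numbers $\beta_\mu$ are bounded. The proof of \eqref{betarec} applies to $\mu$ for every $k$, with $P_Y=(Y,t)$. Therefore
\[
\int\sum_{k\geq0}\beta_\mu(Y,2^{-k})^2\,d\mu(Y)\lesssim\mu(\R^n)+\int\sum_k\alpha_k^2\,d\mu<\infty,
\]
and Theorem~\ref{AT} completes the proof.
\end{proof}

\subsection{From Slices to Graphs}

\begin{proposition}\label{pieces}
Up to a set of $\HH$-measure zero, a $\delta$-flat set is a countable union of compact sets $K$ with the following property. There are a unit vector $e$ and an integer $j$ such that $\diam K\leq2^{-j}$ and, for all $P\in K$ and $k\geq j$, alternative {\rm(ii)} holds with a vector $\nu_k(P)$ whose component orthogonal to $e$ has length at most $8\delta$.
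\end{proposition}

\begin{proof}
By Lemma~\ref{slices}(a), we may assume that the flat set $F$ is compact. Let $e$ range over a finite $\delta$-net of $S^{n-1}$. Let $F_{e,j}$ be the set of $P\in F$ such that
\[
\dist(X+v,F_t)\leq2\delta2^{-k}\qquad\text{whenever }k\geq j,\ v\perp e,\ |v|\leq2^{-k-1}.
\]
Since $F$ is compact, each $F_{e,j}$ is compact.

By Lemma~\ref{slices}(c), at $\HH^{n-1}$-a.e.\ $X\in F_t$ the blow-ups of $\HH^{n-1}|_{F_t}$ converge to Hausdorff measure on a hyperplane. If $e$ is within $\delta$ of the normal to this hyperplane, then $(X,t)\in F_{e,j}$ for large $j$. Thus every slice of $F\setminus\bigcup_{e,j}F_{e,j}$ is $\HH^{n-1}$-null. By Lemma~\ref{slices}(b), this set has $\HH$-measure zero.

Let $P\in F_{e,j}$ and $k\geq j$, and let $v\perp e$ be a unit vector. There is $Y\in F_t$ with $|Y-X-2^{-k-1}v|\leq2\delta2^{-k}$. For $\delta<1/8$ we have $2^{-k-2}<|Y-X|\leq2^{-k}$. So (i) fails at $P$, and (ii) holds. Applying (ii) to $(Y,t)$ gives
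\[
2^{-k-1}|\nu_k(P)\cdot v|\leq4\delta2^{-k},
\]
that is, $|\nu_k(P)\cdot v|\leq8\delta$. Finally, cover $F_{e,j}$ by finitely many compact subsets of diameter at most $2^{-j}$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

By Lemma~\ref{cover} and \eqref{hardy}, it suffices to show that each set $K$ from Proposition~\ref{pieces} lies on a regular graph. Write $X=(x,z)$ and $Y=(y,z')$, where the last coordinate is in the direction $e$. Put $p=(x,t)$ and $p'=(y,s)$.

We divide the inequality in (ii) by $|\nu_k(P)\cdot e|\geq1/2$. For $P,Q\in K$ and $k\geq j$ with $d(P,Q)\leq2^{-k}$, this gives
\[
|z'-z-A_k(P)\cdot(y-x)|\leq2^{1-k}\big(\alpha_k(P)+\alpha_k(Q)\big),\qquad |A_k(P)|\leq16\delta.
\]
Choosing $k$ with $2^{-k-1}<d(P,Q)\leq2^{-k}$, we get $|z'-z|\leq24\delta\,d(P,Q)$. For small $\delta$, it follows that $d(P,Q)\leq2d(p,p')$. Thus $K$ is the graph of a $48\delta$-Lipschitz function $\varphi$ on a compact set $K'\subset\PP^{n-1}$.

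For $k>j$, set $\eta_k(p)=4\alpha_{k-1}(P)$ and $B_k(p)=A_{k-1}(P)$. For $k\leq j$, set $\eta_k(p)=12\delta2^{k-j}$ and $B_k(p)=0$. Then $\sum_k\eta_k^2\lesssim1$ and $|B_k|\leq1$. For all $k\in\Z$ and $p,p'\in K'$ with $d(p,p')\leq2^{-k}$,
\begin{equation}\label{twopointgraph}
|\varphi(p')-\varphi(p)-B_k(p)\cdot(y-x)|\leq2^{-k}\big(\eta_k(p)+\eta_k(p')\big).
\end{equation}

Let $\Delta(w)=\dist(w,K')$, and let $\pi(w)\in K'$ be a Borel choice of nearest point. Let $\psi$ be the Whitney extension of $\varphi$. That is, off $K'$ we set $\psi=\sum_I\varphi(\pi(w_I))\chi_I$, where $\{\chi_I\}$ is a smooth partition of unity adapted to the parabolic Whitney cubes $I$, with centers $w_I$. The standard estimates show that $\psi$ is Lipschitz for $d$ and that
\[
|\nabla_x^2\psi|+|\partial_t\psi|\lesssim1/\Delta\qquad\text{off }K'.
\]
We now verify \eqref{regular}.

If $2r\leq\Delta(w)$, Taylor's theorem gives $\gamma_\psi(w,r)\lesssim r/\Delta(w)$. The square of this bound has bounded integral over $r\leq\Delta(w)/2$ with respect to $dr/r$.

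Suppose that $\Delta(w)<2r$, and choose $k=k(r)$ with $6r\leq2^{-k}<12r$. For $w'\in C'_r(w)$ we have
\[
\Delta(w')<3r,\qquad d(\pi(w'),\pi(w))\leq6r,\qquad |\psi(w')-\varphi(\pi(w'))|\lesssim\Delta(w').
\]
We compare $\psi$ with the affine function in \eqref{twopointgraph} at $p=\pi(w)$, and obtain
\[
\gamma_\psi(w,r)^2\lesssim\eta_k(\pi(w))^2+\avg_{w'\in C'_r(w)}\Big(\eta_k(\pi(w'))^2+1_{\{\Delta(w')<3r\}}\frac{\Delta(w')^2}{r^2}\Big).
\]
By Fubini's theorem, the contribution of these pairs $(w,r)$ to \eqref{regular} is at most
\[
C\int_{C'_{2R}(p)}\Big(\sum_k\eta_k(\pi(w'))^2+\int_{\Delta(w')/3}^\infty\frac{\Delta(w')^2}{r^2}\,\frac{dr}r\Big)\,dw'\lesssim R^{n+1}.
\]
Hence $\psi$ is regular, and Theorem~\ref{main} is proved.\qed

\section{Tangent Points and Uniform Rectifiability}\label{tangents}

We keep the coordinates $P=(x,z,t)$ and $Q=(y,z',s)$, with base points $p=(x,t)$ and $p'=(y,s)$. On a Lip$(1,1/2)$ graph, $\HH$ is comparable to Lebesgue measure on the base.

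\subsection{An Upper Bound for the Coefficient}

\begin{lemma}\label{upper}
Let $A:\R^{n-1}\to\R$ be affine, and let $h\geq0$ be measurable on $\PP^{n-1}$. Suppose that every $Q\in C_r(P)$ with $\pm(z'-A(y))>h(p')$ belongs to $\Omega^\pm$. Then
\[
\int_{r/2}^r\eps(P,u)^2\,\frac{du}u\lesssim\frac{|z-A(x)|^2}{r^2}+\avg_{C'_r(p)}\frac{h^2}{r^2}.
\]
The same holds if the roles of $\Omega^+$ and $\Omega^-$ are exchanged.
\end{lemma}

\begin{proof}
Adding $z-A(x)$ to $A$ and $|z-A(x)|$ to $h$, we may assume that $z=A(x)$. Put $\ell(Q)=z'-A(y)$, and let $U=\{Q\in C_r(P):|\ell(Q)|\leq h(p')\}$. Then $\eps(P,u)\leq\varsigma_{P,u}(U)$ for $u\leq r$.

The function $|\ell|$ dominates the distance to the vertical plane $\{\ell=0\}$. By homogeneity, $\varsigma_{P,u}\{|\ell|\leq\lambda u\}$ is therefore bounded by a constant times the volume of a slab of width $2\lambda$ in a unit cylinder. So it is at most $C\lambda$. Hence $|\ell|\gtrsim u\,\varsigma_{P,u}(U)$ on half of $U$, as measured by $\varsigma_{P,u}$, and
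\[
\eps(P,u)^2\lesssim u^{-1}\int_U|\ell|\,d\varsigma_{P,u}.
\]
Integrating in polar coordinates, and then in $z'$, gives
\[
\int_{r/2}^r\eps(P,u)^2\,\frac{du}u\lesssim r^{-n-3}\int_U|\ell|\,dQ\leq r^{-n-3}\int_{C'_r(p)}h^2.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{char}}

The implication (1)$\Rightarrow$(2) is \eqref{hardy}.

\begin{proof}[Proof that {\rm(3)} implies {\rm(1)}]
We may assume that $F$ lies on the graph of a regular function $\psi$ with Lipschitz constant $L$, and that it consists of tangent points. Let $e$ be the direction of the $z$-axis.

Tangent points belong to neither $\Omega^+$ nor $\Omega^-$. So $F$ avoids the cones \eqref{cones} at each $P\in F$. If the normal $\nu$ at $P$ is orthogonal to $e$, then the projection of $F$ to the base has density zero at $p$. Hence $\nu\cdot e\neq0$ at a.e.\ $P\in F$. At such a point, after possibly exchanging $\Omega^\pm$, there are $M$ and $r_1$ such that
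\[
d(P,Q)<r_1\quad\text{and}\quad\pm(z'-z)>Md(p,p')\quad\Longrightarrow\quad Q\in\Omega^\pm.
\]
For fixed $M$ and $r_1$, this condition is closed in $P$. After a countable decomposition, it is enough to treat the graph over a compact set $K'$ on which $M$, $r_1$, and the orientation are fixed.

Put $\Delta=\dist(\cdot,K')$. Let $p\in K'$, let $r$ be small, and let $Q\in C_r(P)$. Using the cone at a point of $K'$ nearest to $p'$, we see that $Q\in\Omega^\pm$ whenever $\pm(z'-\psi(p'))>(M+L)\Delta(p')$. Thus Lemma~\ref{upper} applies to any affine $A$, with $h=|\psi-A|+(M+L)\Delta$.

For each small dyadic $r$, cover the base by cylinders $C'_r(p_i)$ with bounded overlap. For $p\in C'_r(p_i)$, take $A$ to be the minimizer in $\gamma_\psi(p_i,2r)$. Since $\gamma_\psi(p_i,2r)\lesssim\gamma_\psi(w,u)$ for $w\in C'_r(p_i)$ and $4r\leq u\leq8r$, we obtain
\[
\int_{K'}\int_{r/2}^r\eps(P,u)^2\,\frac{du}u\,dp\lesssim\int_{\{\Delta\leq2r\}}\Big(\int_{4r}^{8r}\gamma_\psi(w,u)^2\,\frac{du}u+\frac{\Delta(w)^2}{r^2}\Big)\,dw.
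\]
By \eqref{regular} and a geometric series, the sum over $r$ is finite. This proves (1).
\end{proof}

\begin{proof}[Proof that {\rm(2)} implies {\rm(3)}]
By Theorem~\ref{main}, it remains to find the tangents. Let $K$ be one of the compact sets from Section~\ref{graphs}, lying on the graph of $\psi$ over $K'$. By Egorov's theorem, we may assume that $\sup_Kb(\cdot,r)\to0$ as $r\to0$. Then $\alpha_k\to0$ uniformly on $K$.

For a.e.\ $p=(x,t)\in K'$, the point $p$ is a parabolic density point of $K'$, the point $x$ is a density point of $K'_t$, and $\psi(\cdot,t)$ is differentiable at $x$. Fix such a point, and let $P\in K$ lie above it. Note that $P\in\Sigma$, since $a(P,r)=1$ for small $r$ when $P\in\Omega^\pm$. Let $\nu$ be a unit normal to the graph of $\psi(\cdot,t)$ at $X$, and let $v_1,\dots,v_{n-1}$ be an orthonormal basis of $\nu^\perp$.

The slice $K_t$ contains points $X+2^{-k-1}v_l+o(2^{-k})$. So (ii) implies that $\nu_k(P)\cdot v_l\to0$ for each $l$. Using (ii) again, we get
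\[
|\nu\cdot(Y-X)|=o(d(P,Q))\qquad\text{as }Q\to P\text{ in }K.
\]
Since $p$ is a density point of $K'$ and $\nu\cdot e\neq0$, it follows that
\begin{equation}\label{fills}
\text{each point of }\big((X+\nu^\perp)\times\R\big)\cap C_r(P)\text{ is within }o(r)\text{ of }K.
\end{equation}

We claim that for each $\theta\in(0,1)$, the cones in \eqref{cones} miss $\Sigma$ when $r$ is small. Otherwise, there is a sequence of points $Q\in\Sigma\setminus\{P\}$ tending to $P$, with $|\nu\cdot(Y-X)|\geq\theta\,d(P,Q)$. Put $r=2d(P,Q)$. Let $\eta>0$ be small, and let $\kappa$ and $\delta_0$ be given by Lemma~\ref{rigid} for the parameters $\eta$ and $1/4$. By \eqref{fills}, there are points of $K$ with time coordinates $t+r^2+o(r^2)$ and spatial coordinates
\[
X_0=X+o(r),\qquad X_*=X+\tfrac12\kappa rv_1+o(r),\qquad X_l=X+\tfrac12rv_l+o(r),\quad1\leq l\leq n-1.
\]
Let $I=[t-r^2/2,t+r^2/2]$. We apply \eqref{bdef} at these points. Outside a subset of $I$ of measure $o(r^2)$, the numbers $m(X_0,\tau,r)$, $m(X_*,\tau,r)$, and $m(X_l,\tau,r)$ are all $o(1)$.

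Fix such a time $\tau$. By Lemma~\ref{rigid}, the function $f_\tau(X_0+r\,\cdot)$ is within $\eta$ of some $\sgn(\nu_\tau\cdot W)$ in $L^1(\omega)$. By \eqref{Nhalf} and \eqref{fluxest}, $|\nu_\tau\cdot v_l|\lesssim\eta+o(1)$ for each $l$. So $\nu_\tau$ is within $C\eta+o(1)$ of $\nu$ or $-\nu$. For one choice of sign,
\[
\int_{B(X,r)}|f_\tau(W)\mp\sgn(\nu\cdot(W-X))|\,dW\leq(C\eta+o(1))r^n.
\]
The ball $B(Y,\theta r/4)$ lies in $B(X,r)$, on one side of the hyperplane $X+\nu^\perp$. Hence
\[
\min_\pm|B(Y,\theta r/4)\cap\Omega_\tau^\pm|\leq(C\eta+o(1))r^n.
\]
The time interval of $C_{\theta r/4}(Q)$ is contained in $I$. If $\eta$ is small in terms of $\theta$, we contradict \eqref{density} at $Q$. This proves the claim.

Each of the two cones is connected, so each lies in $\Omega^+$ or in $\Omega^-$. For small $\theta$, together they fill all but a proportion $O(\theta)$ of $C_r(P)$. By \eqref{density} at $P$, they lie in different sets. Cones on the same side of $X+\nu^\perp$ overlap, so the orientation does not depend on $\theta$. Replacing $\nu$ by $-\nu$ if necessary, we conclude that $P$ is a tangent point.
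\end{proof}

\subsection{Proof of Theorem~\ref{pur}}

By \eqref{hardy}, the Carleson estimate for $\eps$ implies the one for $a$.

Suppose that $a$ satisfies the Carleson estimate. Then so does $b$. Indeed, since $a\leq2$, the function $a(P,2^jr)$ satisfies the estimate with constant $O(1+j)$.

The set $\{Q\in C_r(P):|Y-X|<\theta r\}$ is covered by $O(\theta^{-2})$ cylinders of radius $\theta r$. Its $\sigma$-measure is therefore $O(\theta^{n-1}r^{n+1})$. Fix $\theta$ so that this is at most $\frac12\sigma(C_r(P))$ for all $P\in\Sigma$ and $r>0$. Let $\kappa$ and $\delta_1$ be given by Proposition~\ref{twopoint}. We claim that, for $P\in\Sigma$,
\[
\beta_\Sigma(P,\kappa r)^2\lesssim b(P,r)^2+r^{-n-1}\int_{C_r(P)}b(Q,r)^2\,d\sigma(Q).
\]
If the hypothesis of Proposition~\ref{twopoint} holds, this follows from \eqref{tp}. If it fails, then $b(P,r)+b(Q,r)>\delta_1$ on at least half of $C_{\kappa r}(P)$, as measured by $\sigma$. In that case the right-hand side is bounded below, while $\beta_\Sigma\lesssim1$. This proves the claim. By Fubini's theorem, $\beta_\Sigma$ satisfies the Carleson estimate.

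Finally, suppose that $\Sigma$ is parabolic uniformly rectifiable. We claim that, for $P_0\in\Sigma$ and $r>0$,
\begin{equation}\label{epsbeta}
\int_{C_r(P_0)}\int_{r/2}^r\eps(P,u)^2\,\frac{du}u\,d\sigma(P)\lesssim\beta_\Sigma(P_0,20r)^2\,r^{n+1}.
\end{equation}
Since $\eps\leq1$, we may assume that $\beta_\Sigma(P_0,20r)$ is small. Choose coordinates in which $\{z=0\}$ is a minimizing plane. By the lower ADR bound, $\Sigma\cap C_{10r}(P_0)\subset\{|z|\leq\eta r\}$, where $\eta$ is as small as we wish. The two parts of $C_{10r}(P_0)$ outside this slab are convex, so each lies in $\Omega^+$ or in $\Omega^-$. By \eqref{density}, they lie in different sets. Define
\[
h(y,s):=\sup\{|z'|:(y,z',s)\in\Sigma\cap C_{10r}(P_0)\},
\]
with $\sup\emptyset=0$. A point of $C_{2r}(P_0)$ with $|z'|>h(y,s)$ is joined to the outside of the slab by a vertical segment in $C_{10r}(P_0)\setminus\Sigma$. Hence Lemma~\ref{upper} applies at each $P\in\Sigma\cap C_r(P_0)$, with $A=0$.

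The projection to the base is $1$-Lipschitz, so $|\{h>\lambda\}|\lesssim\sigma(C_{10r}(P_0)\cap\{|z|>\lambda\})$ for every $\lambda>0$. Thus $\int h^2\lesssim\int_{C_{10r}(P_0)}|z|^2\,d\sigma$. Integrating the conclusion of Lemma~\ref{upper} over $P$ proves \eqref{epsbeta}.

We have $\beta_\Sigma(P_0,20r)\lesssim\beta_\Sigma(P,u)$ for $P\in C_r(P_0)$ and $40r\leq u\leq80r$. We sum \eqref{epsbeta} over a maximal $r$-separated set of points $P_0$, and then over dyadic $r$. This gives the Carleson estimate for $\eps$.\qed

\subsection{Sharpness}\label{examples}

In both examples, $\Omega^\pm=\{\pm(z-\psi(t))>0\}$ for a continuous function $\psi$ of time alone.

\begin{example}
Let $M$ be large, and let $\psi(t)=\sum_{j\geq1}j^{-1/2}M^{-j/2}\cos(M^jt)$. Splitting the series at the index $j$ with $M^{-j}\approx|h|$ gives
\[
|\psi(t+h)-\psi(t)|\lesssim|h|^{1/2}\big(\log(2+1/|h|)\big)^{-1/2}.
\]
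Thus \eqref{density} holds, and every point of $\Sigma$ is a tangent point. Moreover, $\eps(P,r)\lesssim(\log(2+1/r))^{-1/2}$ on $\Sigma$. So $\int_0^1\eps(P,r)^\lambda\,dr/r<\infty$ on $\Sigma$ for every $\lambda>2$.

Now take $r^2=2\pi M^{-j}$ and $\tau\in(t-r^2,t)$. The $j$-th term of the series runs through a full period on this interval. The other terms contribute $O(M^{-1/2}j^{-1/2}r)$ to $\psi(\tau)-\psi(t)$. Hence the average of $|\psi(\tau)-\psi(t)|$ is at least $cj^{-1/2}r$. Since $E(X,\rho,\tau)\geq|\avg_{\partial B(X,\rho)}f_\tau|$, we get $a(P,r)\gtrsim j^{-1/2}$. Therefore $\int_0^1a(P,r)^2\,dr/r=\infty$ at every $P\in\Sigma$.

By Theorem~\ref{char}, $\Sigma$ meets every regular graph in a set of $\HH$-measure zero. So tangents do not imply the $\eps^2$ condition, and Theorem~\ref{main} fails for every exponent larger than $2$.
\end{example}

\begin{example}
Let $S_j$ be the $8^{-j}$-neighborhood of $4^{-j}\Z$. Choose Lipschitz functions $0\leq\psi_j\leq2^{-j}$ that equal $2^{-j}$ on $4^{-j}\Z$ and vanish outside $S_j$. Put $\psi=\sum_{j\geq1}\psi_j$.

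For a.e.\ $t$, there is $J$ such that $\dist(t,4^{-j}\Z)\geq j^{-2}4^{-j}>2\cdot8^{-j}$ for all $j\geq J$. Let $P\in\Sigma$ have such a time coordinate, and put $S=\bigcup_{j\geq J}S_j$. For $\tau\notin S$ we have $|\psi(\tau)-\psi(t)|\lesssim_J|\tau-t|$. Hence $\eps(P,u)\lesssim_Ju+\varsigma_{P,u}(\R^n\times S)$. Integrating in polar coordinates,
\[
\int_0^1\eps(P,u)\,\frac{du}u\lesssim_J1+\sum_{j\geq J}\int_{S_j\cap(t-1,t+1)}\frac{d\tau}{|\tau-t|}\lesssim1+\sum_jj^22^{-j}<\infty.
\]
Since $\eps\leq1$, the $\eps^2$ condition holds at $P$.

On the other hand, let $s_j$ be a point of $4^{-j}\Z$ nearest to $t$. Then $\psi(s_j)-\psi(t)\geq2^{-j}-C_J4^{-j}$, while $|s_j-t|^{1/2}\leq2^{-j}$. So $P$ is not a tangent point. Thus Theorem~\ref{char} fails without \eqref{density}, even when $\Sigma$ is the graph of a continuous function.
\end{example}

\end{document}
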